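\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Mres}{Main Result}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The coupling function of an arbitrary board]{The coupling function of an arbitrary board:\\ domino statistics to order $1/n$ and on all mesoscopic scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A \emph{board} is a finite set of checkerboard squares that can be tiled with dominoes, and a \emph{pattern} is a set of non-overlapping dominoes. How likely is a uniformly random tiling to contain a given pattern? If the pattern covers black squares $b_1,\dots,b_k$ and white squares $w_1,\dots,w_k$, the answer is $|\det K^{-1}(b_i,w_j)|$, where $K$ is the Kasteleyn matrix of the board \cite{Ken}. Everything therefore depends on the \emph{coupling function} $K^{-1}$.

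Helfgott \cite{Hel} found this function for the Aztec diamond, as a sum of products of Krawtchouk polynomials. Chhita, Johansson and Young \cite{CJY} extended his formula to biased weights and obtained the limiting statistics inside the arctic curve. Formulas and local limits are now known for periodic weights \cite{BB} and for a larger family of special shapes \cite{BBG}. Asymptotics are also known for Temperleyan and piecewise Temperleyan boards \cite{KenC,Rus}.

For a general board, Cohn, Kenyon and Propp \cite{CKP} proved that there is a limit shape, and predicted that its slope determines the local statistics. In the parallel theory of lozenges, Aggarwal \cite{Agg} proved this prediction, as a limit theorem for fixed patterns, and Huang \cite{Hua} has approximated the coupling function of polygons.

We determine the coupling function of an arbitrary board, wherever its limit shape is liquid, at all distances small compared with the board. This gives the optimal rate of convergence of pattern probabilities and the form of the first correction. It also governs patterns of any size that is small compared with the board.

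We tilt the checkerboard by $45$ degrees, so that black squares are centered on $\ZZ^2$ and white squares on $\ZZ^2+(\frac12,\frac12)$. The \emph{height function} of a tiling lives on the corners of the squares. Along a side with a white square on its left, it rises by $\frac34$ if a domino lies across the side and falls by $\frac14$ otherwise. Let $H$ be its mean, read at the corners in $\ZZ^2+(\frac12,0)$. A slope $s$ is \emph{liquid} if $|s_1|,|s_2|<\frac12$.

\begin{Def}
A sequence of boards $D_n$ is \emph{liquid} on an open set $\Omega\subset\RR^2$ if $D_n$ contains all squares centered in $n\Omega$ and, up to additive constants, $H_n(nx)/n$ converges locally uniformly on $\Omega$ to a $C^1$ function $h$ with liquid gradient.
\end{Def}

Nothing else is assumed about the board outside $n\Omega$. By \cite[Theorem 1.1]{CKP}, the definition covers the liquid region of any simply connected boards whose rescaled shapes and boundary heights converge. In particular it covers the interior of the arctic circle of the Aztec diamond.

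Let $d$ run over $\{\pm\frac12\}^2$. Put $\epsilon_d=-1$ for $d=(\frac12,\frac12)$ and $\epsilon_d=1$ otherwise. For $\theta\in\CC^2$ put
\[
p(\theta)=\sum_d\epsilon_de^{\theta\cdot d},\qquad
Z_\theta(x)=2\pi i\,\bigl(x_2\,\partial_1p(\theta)-x_1\,\partial_2p(\theta)\bigr).
\]
Let $\Sigma$ be the set of zeros $\theta=\beta+i\xi$ of $p$ with $0<\xi_1<\pi$ and $-\pi<\xi_2<0$. The formula $s=\xi/\pi+(-\frac12,\frac12)$ identifies $\Sigma$ with the set of liquid slopes. The translation-invariant Gibbs measure $\mu_s$ of \cite{KOS} has coupling function $G_\theta(b-w)$, where
\[
G_\theta(x)=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}\frac{e^{(\beta+it)\cdot x}}{p(\beta+it)}\,dt .
\]
We write $B_r$ for the disc of radius $r$ about $0$, and $d^\perp=(-d_2,d_1)$.

\begin{Mres}
Let $D_n$ be liquid on a disc about the origin. For some $c>0$ and all large $n$ the following hold.

\textup{(a)} There is a smooth $\Phi:B_{cn}\to\CC$, whose gradient lies within $O(1/n)$ of a fixed compact subset of $\Sigma$ and whose second derivatives are $O(1/n)$, such that for all $b,w\in B_{cn}$
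\[
K^{-1}(b,w)=2\re\frac{e^{\Phi(b)-\Phi(w)}}{Z_{\nabla\Phi(w)}(b-w)}
+|e^{\Phi(b)-\Phi(w)}|\cdot O\Bigl(\frac1{|b-w|^2}+\frac1n\Bigr).
\]

\textup{(b)} There are $\theta\in\Sigma$ and complex numbers $\gamma,\kappa=O(1/n)$, depending on $n$, such that for $b,w$ in any fixed bounded set
\[
K^{-1}(b,w)=G_\theta(b-w)+2\re\bigl[\gamma\,Z_\theta(b+w)\,e^{\theta\cdot(b-w)}+\kappa\,e^{\theta\cdot b-\bar\theta\cdot w}\bigr]+O(n^{-3/2}).
\]
Let $s_n$ be the mean of $(b-w)^\perp$ for the domino $bw$ covering the origin. Then $s_n\to\nabla h(0)$, and every fixed pattern $M$ has probability
\[
\mu_{s_n}(M)+O(1/n).
\]
If $D^2h(0)\ne0$, no sequence of translation-invariant measures achieves $o(1/n)$ for all $M$.

\textup{(c)} Let $D_n'$ be a second such sequence, or a sequence of Gibbs measures $\mu_s$ whose slopes have a liquid limit. Let $r\to\infty$ with $r=o(n)$, and fix $0<\lambda<1$. If $\osc_{B_r}(H_n-H_n')\to0$, then the two laws of the set of dominoes meeting $B_{\lambda r}$ are at total variation distance $o(1)$. Conversely, if that distance is $o(1)$ for $B_r$, then $\osc_{B_{\lambda r}}(H_n-H_n')\to0$.
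\end{Mres}

In (b), $\gamma$ records the curvature of the limit shape, while $\kappa$ is the amplitude of an oscillation at the scale of the lattice. Part (c) says that, below the scale of the board, the edge of the board acts on the tiling only through the mean height.

The proof has four steps.
\begin{enumerate}
\item Bound $K^{-1}$ to within a factor $e^{o(n)}$, by counting tilings with two holes.
\item Show, by Euler's formula, that the signs of a column of $K^{-1}$ have no dislocations.
\item Show that a discrete solution with these two properties is the real part of a smooth exponential. This leads to (a) and (b).
\item Apply the same results to the board with a large pattern removed. This leads to (c).
\end{enumerate}
The first two steps adapt known devices, which are credited where they occur. Most of the new work is in the third.

\section{The Kasteleyn matrix}

From now on a board is identified with its dual graph. A \emph{Kasteleyn matrix} $K_D(w,b)$ is a signed adjacency matrix in which a cycle of length $2k$ enclosing $m$ vertices of $D$ has sign $(-1)^{k+m+1}$. Every board has one \cite{Kast,Hel}. Deleting the vertices of a pattern preserves the condition.

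On the whole lattice we use the \emph{standard signs} $K(w,w+d)=\epsilon_d$. By negating rows and columns we make $K_D$ standard on the disc under study. A \emph{solution} is a function $f$ on black vertices with $Kf=0$. Constants are uniform for $\theta$ in compact subsets of $\Sigma$, and we abbreviate $Z=Z_\theta$ and $p'=\nabla p(\theta)$.

\subsection{What do solutions look like?}

With $z=e^{\theta_1}$, the equation $p=0$ reads $e^{\theta_2}=(z+1)/(z-1)$. Thus $\Sigma$ is a copy of the upper half-plane. The map $Z:\RR^2\to\CC$ is an orientation-preserving isomorphism, and $p'\cdot\nabla$ is a multiple of $\partial/\partial\bar Z$. Write $Z(x)=\tau\cdot x$, also for $x\in\CC^2$. The vector $\tau$ is tangent to $\Sigma$.

Let $\vartheta(t)\in\Sigma$ have first coordinate $\beta_1+it$, for $0<t<\pi$. Taking a residue in the second variable gives
\begin{equation}\label{eq:arc}
G_\theta(x)=\pm\frac1\pi\re\int\frac{e^{\vartheta(t)\cdot x}}{\partial_2p(\vartheta(t))}\,dt .
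\end{equation}
The sign is $+$ and the range is $(\xi_1,\pi)$ if $x_2>0$. The sign is $-$ and the range is $(0,\xi_1)$ if $x_2<0$. The function $\re\vartheta_2(t)$ is decreasing, with non-zero derivative at $\xi_1$. On the range of integration we therefore have
\begin{equation}\label{eq:decay}
\re(\vartheta-\theta)\cdot x\le-c|x_2|\,|\vartheta-\theta|,\qquad |\partial_2p(\vartheta)|^{-1}\le Ce^{|\vartheta-\theta|}.
\end{equation}
The two coordinates may be exchanged. Expanding at the endpoint $\theta$, we recover the known estimate \cite{KOS}
\begin{equation}\label{eq:G}
G_\theta(x)=2\re\frac{e^{\theta\cdot x}}{Z(x)}+O\Bigl(\frac{e^{\beta\cdot x}}{|x|^2}\Bigr).
\end{equation}
Moving $\theta$ along $\Sigma$ by $a\tau+O(|a|^2)$ changes $G_\theta(x)$, for fixed $x$, by $2\re(ae^{\theta\cdot x})+O(|a|^2)$. Indeed, the other endpoint in \eqref{eq:arc} moves along the real $z$-axis and contributes nothing to the real part.

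Let $\chi$ be the indicator of a disc of radius $\rho$. The matrix $J=K\chi-\chi K$ has $O(\rho)$ non-zero entries, all on edges crossing the circle. If $\Gamma$ is $G_\theta$ or $K_D^{-1}$, we have \emph{Cauchy's formulas}
\begin{equation}\label{eq:cauchy}
\chi f=\Gamma\chi Kf+\Gamma Jf,\qquad \chi R\tilde\chi=-\Gamma JR\tilde J\Gamma .
\end{equation}
In the second, $\tilde\chi$ and $\tilde J$ belong to another disc, and $KR=0=RK$ near both discs.

Suppose $Kf=\delta_w$. Summing $K\chi f$ against $e^{-\theta\cdot x}$ gives zero, and hence
\begin{equation}\label{eq:res}
\max_{||b-w|-\rho|\le1}|f(b)|\,e^{-\beta\cdot(b-w)}\ge c/\rho .
\end{equation}
Balls in $\CC^2$ will be written $\BB_r$ or $\BB(x,r)$.

\begin{Lem}\label{lem:plus}
Let $f$ be a real solution on $B_\ell$ with $|f|\le e^{\beta\cdot x}$. There is a holomorphic function $F$ on $\BB_{c\ell}$ such that $|F|\le C$, $f=\re(e^{\theta\cdot x}F)$ at the black vertices of $B_{c\ell}$, and
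\begin{equation}\label{eq:diff}
\sum_d\epsilon_de^{\theta\cdot d}F(x+d)=0 .
\end{equation}
\end{Lem}

\begin{proof}
By \eqref{eq:cauchy}, $f$ is a combination of $O(\ell)$ functions $G_\theta(\cdot-w)$ with $|w|\asymp\ell$ and real coefficients $O(e^{\beta\cdot w})$. Write each by \eqref{eq:arc}, using the larger coordinate of $w$. By \eqref{eq:decay}, the integral extends holomorphically to $x\in\BB_{c\ell}$ and is $O(|e^{\theta\cdot(x-w)}|/\ell)$ there. Finally, $p(\vartheta)=0$ gives \eqref{eq:diff}.
\end{proof}

Taylor's formula and \eqref{eq:diff} give
\begin{equation}\label{eq:CR}
|p'\cdot\nabla F(x)|\le C\max_{\BB(x,1)}|D^2F| .
\end{equation}
In particular, on a smaller ball $\BB_{c\ell}$, the $F$ of the lemma is a holomorphic function of $Z$ plus $O(1/\ell)$.

\subsection{Why does the limit shape control the size of $K^{-1}$?}

\begin{Prop}\label{prop:rough}
Let $D_n$ be liquid on a connected set $\Omega$, with standard signs on $n\Omega$. Let $\beta(s)$ be the real part of the point of $\Sigma$ with slope $s$. There is a function $\psi$ with $\nabla\psi=\beta(\nabla h)$ such that
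\[
|K_{D_n}^{-1}(b,w)|\le\exp\bigl(n\psi(b/n)-n\psi(w/n)+o(n)\bigr)
\]
uniformly for $b/n,w/n$ in any compact subset of $\Omega$. For large $n$, every edge in the dilate of that subset has positive probability.
\end{Prop}

\begin{proof}
\emph{Two holes.} Let $m(b,w)$ be the number of matchings of $D-\{b,w\}$ divided by the number of matchings of $D$. Then $|K_D^{-1}|\le m$. If $b'$ is adjacent to $w$, then
\begin{equation}\label{eq:tri}
m(b,w)\,m(b',w')\le2\,m(b,w').
\end{equation}
Inequalities of this kind appear in \cite{JSV}. This one is trivial if $b=b'$ or $w=w'$. Otherwise, superimpose two matchings counted on the left. The path starting at $w$ ends at $b$ or at $w'$. Exchange the matchings along it, and add the edge $b'w$ to the one that now misses both its ends. In each of the two cases we get an injection into pairs of matchings of $D$ and $D-\{b,w'\}$.

Put $\phi(b)=\log\max_{w'}m(b,w')$ and $\phi(w)=\max_{b'\sim w}\phi(b')$. Then
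\begin{equation}\label{eq:gauge}
m(b,w)\le2e^{\phi(b)-\phi(w)},\qquad \phi(b)\le\phi(w)\quad\text{if }b\sim w .
\end{equation}
We shall show that $\phi(nx)/n\to\psi$, up to constants.

\emph{A maximum principle.} Let $U$ be a set of vertices in the region, and $\partial U$ the set of their outside neighbors. Let $f=e^{i\pi(x_1-x_2)/2}$, a solution of modulus one. If $K(f1_U)(w)\ne0$, then $w$ lies in $\partial U$ or has a neighbor there, so $\phi(w)\ge\min_{\partial U}\phi$. From $f1_U=K_D^{-1}K(f1_U)$ and \eqref{eq:gauge} we get
\[
\min_U\phi\ge\min_{\partial U}\phi-C\log n,
\]
first at black vertices and then at white ones. Exchanging the colors gives $\max_U\phi\le\max_{\partial U}\phi+C\log n$.

\emph{Interfaces.} Let $A$ be a set of squares containing all the neighbors of each of its black squares. Its boundary splits into oriented curves with a white square always on the left. Such a curve turns at every step, so $2j$ steps have displacement at most $j$ in the $\ell^1$ norm. The mean height changes by $\PP(e)-\frac14$ when the curve crosses an edge $e$. Summing over the $2j$ edges crossed,
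\begin{equation}\label{eq:cross}
\sum\PP(e)\ge\tfrac j2-j\max_i\|\partial_ih\|_\infty-o(n)\ge cj-o(n).
\end{equation}
For a closed curve the sum is exactly $j/2$.

Suppose $\PP(bw)=0$. Let $A$ be the set reachable from $w$ by moving from white to black along edges of positive probability, and from black to white along any edge. Then $b\notin A$, since otherwise we could perturb the fractional matching $\PP(\cdot)$ along a cycle so as to use $bw$. Every edge leaving $A$ has probability zero. So the boundary curve crossing $bw$ can neither close up nor have length of order $n$. This proves the last assertion.

Next let $x,y$ lie in a disc of radius $\rho=tn$, with $t$ small and fixed, and let
\[
\phi(y)+C\log n<a<\phi(x)-C\log n.
\]
By the maximum principle, the component of $x$ in $A=\{\phi>a\}$ and that of $y$ in its complement both have diameter at least $\rho$. Closed curves of fewer than $\rho/2$ steps cannot separate them. Hence a longer boundary curve of $A$ meets the disc. Apply \eqref{eq:cross} to a piece of it and integrate in $a$. We obtain
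\[
c\rho\,\bigl(\phi(x)-\phi(y)-2C\log n\bigr)\le\sum_{bw}\PP(bw)\bigl(\phi(w)-\phi(b)\bigr)\le C\rho^2,
\]
where the sum is over the edges of the tripled disc, and the last step uses \eqref{eq:gauge}. So $\phi(nx)/n$ has locally uniform subsequential limits $\psi$, and they are locally Lipschitz.

\emph{The gradient.} Let $\psi$ be differentiable at $x$, with gradient $\alpha$. Take a box at $nx$ with $j^2$ vertices of each color. Let $j/n\to0$ so slowly that $\phi$ and $H$ are affine on the box up to $o(j)$, with gradients $\alpha$ and $\nabla h(x)$. Restrict the matrices
\[
K_\alpha=K(w,b)e^{\alpha\cdot(b-w)},\qquad \Gamma=K_D^{-1}(b,w)e^{-\alpha\cdot(b-w)}
\]
to the box. The entries of $\Gamma$ are at most $e^{o(j)}$. If $Y$ is the sum of $b-w$ over the dominoes in the box, then for $\alpha'\in\RR^2$
\[
\EE\,e^{(\alpha'-\alpha)\cdot Y}=\det\bigl(I+(K_{\alpha'}-K_\alpha)\Gamma\bigr).
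\]

Let $\mathcal R(\alpha)$ be the mean of $\log|p(\alpha+it)|$ over $t\in[-\pi,\pi]^2$; this is a convex function. Close the box into a torus, with unimodular twists, to get a matrix $T_\alpha$. Its singular values are the values of $|p(\alpha+it)|$ on a shifted $j\times j$ grid. By averaging, we can choose the twists so that $|\det T_\alpha|\ge e^{j^2\mathcal R(\alpha)}$.

Now $(I+(K_{\alpha'}-K_\alpha)\Gamma)T_\alpha$ differs from $T_{\alpha'}$ by a matrix of rank $O(j)$ and norm $e^{o(j)}$. By Weyl's inequalities, for each $\delta>0$ its determinant is at most $e^{o(j^2)}\prod\max(\sigma,\delta)$ in modulus, where $\sigma$ runs over the singular values of $T_{\alpha'}$. Letting $\delta\to0$ and using Jensen's inequality,
\[
(\alpha'-\alpha)\cdot\EE Y/j^2\le\mathcal R(\alpha')-\mathcal R(\alpha)+o(1).
\]
Summing height increments along the rows and columns of the box shows that $\EE Y/j^2\to\bar d$, where $\bar d^\perp=\nabla h(x)$. Thus $\bar d$ is a subgradient of $\mathcal R$ at $\alpha$.

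Jensen's formula gives $\nabla\mathcal R(\beta)=(\frac12+\frac{\xi_2}\pi,\frac12-\frac{\xi_1}\pi)$ on $\Sigma$, that is, $\nabla\mathcal R(\beta(s))^\perp=s$. The map $s\mapsto\beta(s)$ is a local diffeomorphism, so convexity forces $\alpha=\beta(\nabla h(x))$. This holds almost everywhere, and it determines $\psi$ up to a constant.
\end{proof}

\begin{Def}
Fix $\theta\in\Sigma$ and an open disc or annulus $\Omega$. A board is \emph{$(\eps,L)$-flat} on $\Omega$ if it contains $L\Omega$ with standard signs, all edges there have positive probability, and $|K_D^{-1}(b,w)|\le e^{\beta\cdot(b-w)+\eps L}$ for $b,w\in L\Omega$.
\end{Def}

For any $\eps>0$, the boards of the Main Result are $(\eps,\delta n)$-flat on the unit disc, provided that $\delta$ is small and $n$ is large.

\subsection{How often does $K^{-1}$ change sign?}

Let $f$ be real, and assign a sign to each of its zero values. To a step $b\to b+e_1$ attach $1$ if the sign changes and $0$ if not. To a step $b\to b+e_2$ attach $-1$ or $0$ in the same way. Reversed steps get opposite numbers. The \emph{count} of a path is the sum over its steps.

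We shall use the following rule. Suppose that $f=\varrho\cos\varphi$ along a path, with $\varrho>0$, and that $\varphi$ changes by an amount in $(0,\pi)$ in the direction $e_1$ and in $(-\pi,0)$ in the direction $e_2$. Then the count is the change in the integer nearest to $\varphi/\pi$, with ties decided by the assigned signs. For a closed path it is twice the winding number of $e^{i\varphi}$.

The \emph{dislocation} at a white vertex $w$ is the count of the counterclockwise unit square around it. By inspection it equals $N(w)-2$, where $N(w)$ is the number of sign changes of $K(w,b)f(b)$ as $b$ goes around $w$. The count of the boundary of a union of such squares is the sum of the dislocations inside.

\begin{Lem}\label{lem:euler}
In a flat board, let $f$ be a non-zero real combination of $k$ columns $K_D^{-1}(\cdot,w_j)$, with sources $w_j\in L\Omega$. Signs can be assigned so that the dislocations in $L\Omega$ away from the sources are non-negative and sum to at most $2(k-1)$. If $k=1$, the source has dislocation $-2$.
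\end{Lem}

\begin{proof}
Let $D_0$ be the component containing $L\Omega$ of the graph of edges of positive probability. We use three facts about such components \cite[Chapter 4]{LP}: they are the diagonal blocks of a block triangular form of $K_D$; $D_0$ is $2$-connected; and $D_0-\{b,w\}$ has a perfect matching for all $b,w\in D_0$.

By the first fact we may replace $D$ by $D_0$. By the third, a small generic perturbation of the edge weights and of the coefficients makes every value of $f$ non-zero. Use the resulting signs.

The boundary of each face of $D_0$, the outer one included, encloses an even number of vertices of $D$. If its length is $2j$, its sign is therefore $(-1)^{j+1}$. So $K(w,b)f(b)$ cannot change sign at all $j$ of its white corners. By Euler's formula,
\[
\sum_wN(w)\le\sum_{\text{faces}}(j-1)=\#\text{edges}-\#\text{faces}=2\,\#\text{white vertices}-2 .
\]
Away from the sources $Kf=0$, and so $N(w)\ge2$. The lemma follows.
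\end{proof}

Counts of a similar kind underlie the convex embeddings of \cite{KS,KLRR}.

\section{An analytic problem}

We now know that a column of $K^{-1}$ is not too large, and that it has no dislocations except at its source. The problem of this section is to describe all such functions.

\begin{Def}
An \emph{$\eta$-phase} of $f$ on a disc of radius $\rho$ is a smooth complex function $\Phi$ such that $f=\re e^\Phi$ at black vertices, $\sum_d\epsilon_de^{\Phi(x+d)}=0$ identically, and $\rho^j|D^j(\nabla\Phi-\theta)|\le\eta$ for $0\le j\le20$.
\end{Def}

Since $0<\xi_1<\pi$, we have for $\vartheta$ near $\theta$ and $a\in\CC$
\begin{equation}\label{eq:two}
|a|\asymp|\re a|+|\re(ae^{\vartheta_1})| .
\end{equation}
Thus $|e^{\Phi(b)}|\asymp|f(b)|+|f(b+e_1)|$ when $\eta$ is small.

\begin{Prop}\label{prop:phase}
There are $c_0,\eps_0,C>0$ with the following property. Let $\eps\le\eps_0$ and $L\ge L_0(\eps)$. Let $f\not\equiv0$ be a real solution without dislocations on a disc of radius $L$, whose center we take as origin. Suppose that
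\[
|f(x)|\le e^{\beta\cdot x+\eps L}\max_{|b|\le2}|f(b)|
\]
on this disc. Then $f$ has a $C\eps$-phase on $B_{c_0L}$.
\end{Prop}

\begin{proof}
By Lemma \ref{lem:plus}, $f=\re f^+$ with $f^+$ holomorphic on $\BB_{cL}$. Fix a real point $x$. Call $(\ell,\vartheta,T)$, with $\vartheta\in\Sigma$, \emph{good} if $F(y)=f^+(y)e^{-\vartheta\cdot y}$ satisfies
\[
\sup_{\BB(x,\ell)}|F|\le e^T\sup_{\BB(x,\ell/2)}|F| .
\]
For $|x|\le cL/8$, the triple $(cL/2,\theta,2\eps L)$ is good.

We claim that there are constants $\lambda<1$, $T_0$ and $\eps_1$ such that, if $(\ell,\vartheta,T)$ is good, $\vartheta$ is near $\theta$, and $T_0\le T\le\eps_1\ell$, then
\begin{equation}\label{eq:improve}
(\lambda\ell,\vartheta',\lambda^{3/2}T)\ \text{ is good for some }\vartheta'\in\Sigma\text{ with }|\vartheta'-\vartheta|\le CT/\ell .
\end{equation}
It is enough to prove \eqref{eq:improve} along a subsequence of any sequence of examples with $T\to\infty$ and $T/\ell\to0$. We may assume that $\vartheta$ converges. In Steps 1--4, $Z$, $\tau$ and $p'$ are taken at $\vartheta$ or at its limit.

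Normalize $\sup_{\BB(x,\ell/2)}|F|=1$ and put $v(y)=T^{-1}\log|F(x+\ell y)|$. These functions are plurisubharmonic on $\BB_1$, are at most $1$, and have supremum $0$ on $\BB_{1/2}$. Such functions form a relatively compact family in $L^1_{\rm loc}$. Along a subsequence, $v\to v_\infty$. Hartogs' lemma says that $\limsup\max_S(v-g)\le\max_S(v_\infty-g)$ for compact $S$ and continuous $g$ \cite[\S3.2]{Hor}. We work in a small fixed neighborhood of $0$.

\emph{Step 1: the limit depends only on $Z$.} Let $e$ be $e_1$ or $e_2$, so that $e,p'$ is a basis of $\CC^2$. Fix a small constant $c_1$, and let $A$ be large and $\delta$ small. Maximize
\[
v(y+\sigma e+tp')-A|\sigma|-\delta|t|-A(|t|-c_1)_+
\]
over complex $\sigma,t$ with $|\sigma|,|t|\le3c_1$. If $|\sigma|$ or $|t|$ exceeds $2c_1$ at the maximum, the maximum is at most $1-Ac_1$.

Otherwise, on the ball of radius $\ell/(AT)\to\infty$ about the maximizing point, $|F|$ is at most a constant times its value at that point. Cauchy's estimates and \eqref{eq:CR} give $|p'\cdot\nabla F|\le C(AT/\ell)^2|F|$ there. The derivative of $v$ in $t$ is thus $O(A^2T/\ell)$, which is eventually less than $\delta$. This forces $t=0$. Hence, for $|t|\le c_1$,
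\begin{equation}\label{eq:line}
v(y+tp')\le\delta+\max\Bigl\{1-Ac_1,\ \max_{|\sigma|\le3c_1}\bigl(v(y+\sigma e)-A|\sigma|\bigr)\Bigr\}.
\end{equation}

Take any sequence of complex lines parallel to $e$ that converges to $y+\CC e$. Let $\tilde v(\sigma)$ be a subsequential limit, possibly $-\infty$, of the restrictions of $v$ to these lines. Apply \eqref{eq:line} at their points, use Hartogs' lemma, and let $A\to\infty$ and $\delta\to0$. We get
\[
v_\infty(y+\sigma e+tp')\le\tilde v(\sigma)\le v_\infty(y+\sigma e).
\]
By the maximum principle in $t$, equality holds. So $v_\infty=v^\flat(Z)$ with $v^\flat$ subharmonic. Moreover, the restrictions of $v$ converge in $L^1_{\rm loc}$ along \emph{every} such sequence of lines.

\emph{Step 2: the limit is harmonic.} Let $\nu=\Delta v^\flat/2\pi$, regarded through $Z$ as a measure on the real plane. Take a small rectangle with sides parallel to the axes, lying on lines of $\nu$-measure zero. Approximate its dilate by a lattice rectangle.

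Consider one side and the complex line containing it. On a disc of radius $c\ell$ in this line, containing the side well inside, write $F=e^g\prod(\sigma-a_j)$. By Step 1, the rescaled counting measure of the zeros $a_j$, divided by $T$, tends to $\nu$. Likewise $\re g/T$ tends, up to constants, to the harmonic part of $v^\flat$.

Let $Q$ be the product of the factors with $|\im a_j|\le\delta\ell$. Then $\limsup(\deg Q)/T$ tends to $0$ with $\delta$. Along the side, the argument of $F/Q$ changes by $O(T/\delta\ell)=o(1)$ per step. The argument of $Q$ has total variation at most $\pi\deg Q$, if a real zero is counted as a jump of $\pi$. The counting rule therefore applies at all but $O(\deg Q)$ steps. If the side has displacement $\Delta x$, then
\[
\pi\cdot\text{count}=\im\vartheta\cdot\Delta x+\Delta\arg(F/Q)+O(1+\deg Q).
\]
Here $\Delta\arg(F/Q)$ is $\Delta\im g$ plus the angles that the side subtends at the remaining zeros. Divide by $T$, pass to the limit, and then let $\delta\to0$. This term tends to the integral of the conjugate differential $*dv^\flat$ along the side.

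Now add the four sides. The total count is zero, and so $\nu$ gives the rectangle mass zero. Thus $v^\flat$ is harmonic near $0$.

\emph{Step 3: iteration.} The limits $v_\infty$ are bounded in $L^1_{\rm loc}$. Hence
\[
v_\infty(y)=v_\infty(0)+\re(aZ(y))+O(|y|^2),\qquad |a|\le C,
\]
with uniform constants. Choose $\vartheta'=\vartheta+a\tau T/\ell+O(T^2/\ell^2)$ in $\Sigma$. By Hartogs' lemma and $L^1$ convergence, the triple $(\lambda\ell,\vartheta',(C\lambda^2+o(1))T)$ is good. For small $\lambda$ this proves \eqref{eq:improve}.

Iterate until $T<T_0$. The ratios $T/\ell$ decrease geometrically, so $\vartheta$ stays within $C\eps$ of $\theta$. We stop at a scale $\ell\ge cL^{1/3}$.

\emph{Step 4: the last scale.} If $T\le T_0$ and $\ell\to\infty$, the normalized functions $F(x+\ell y)$ have non-zero holomorphic subsequential limits. By \eqref{eq:CR} these depend only on $Z$. A zero at the origin would give a small rectangle with positive winding number, and hence a dislocation. By compactness, $|F|\ge c$ on $\BB(x,c\ell)$ when $L$ is large.

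So $\Phi=\log f^+$ is defined on a real disc of radius $cL$. There, $\omega=\nabla\Phi-\theta$ satisfies
\begin{equation}\label{eq:apriori}
|\omega|\le C\eps,\qquad |D^j\omega|\le C_jL^{-(j+1)/3}\quad(j\ge1).
\end{equation}

\emph{Step 5: smoothness on the scale $L$.} Put $\omega_d(x)=\int_0^1d\cdot\omega(x+td)\,dt$. The difference equation for $f^+$ reads
\[
p'\cdot\omega=-\sum_d\epsilon_de^{\theta\cdot d}\bigl[(\omega_d-d\cdot\omega)+(e^{\omega_d}-1-\omega_d)\bigr].
\]
Since $\omega$ is a gradient, $(p'\cdot\nabla)\omega=\nabla(p'\cdot\omega)$. Let $\|\cdot\|_{k,B}$ be the scale-invariant $C^{k,1/2}$ norm on a disc $B$ of radius $\rho\ge10$, and take $k=20$. The interior Schauder estimate for $\bar\partial$ gives
\[
\|\omega\|_{k,B/2}\le C\bigl(\eps+\eps\|\omega\|_{k,B}+\rho^{-1}\|\omega\|_{k+1,B}\bigr).
\]
By interpolation,
\[
\rho^{-1}\|\omega\|_{k+1,B}\le\delta\|\omega\|_{k,B}+C_\delta\rho^{-m}\|\omega\|_{k+m,B}.
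\]
For $m=3k+6$ and large $L$, the last term is $O(C_\delta\eps)$ by \eqref{eq:apriori}. Hence
\[
\|\omega\|_{k,B/2}\le C_\delta'\eps+C(\eps+\delta)\|\omega\|_{k,B}.
\]
For $\rho<10$ this is immediate from \eqref{eq:apriori}.

Let $S$ be the supremum of $\|\omega\|_{k,B}$ over discs $B$ whose fourfold dilates lie in the domain. It is finite. Covering each such disc by boundedly many smaller ones, we find $S\le CC_\delta'\eps+C(\eps+\delta)S$. For small $\delta$ and $\eps_0$ this gives $S\le C\eps$.
\end{proof}

How different can the phases of two columns be? By Taylor's formula, an $\eta$-phase on a disc of radius $\rho$ satisfies $p(\nabla\Phi)=O(\eta/\rho)$. The difference $u=\tilde\Phi-\Phi$ of two phases therefore solves the uniformly elliptic equation
\begin{equation}\label{eq:belt}
V\cdot\nabla u=p(\nabla\tilde\Phi)-p(\nabla\Phi)=O(\eta/\rho),\qquad V=\int_0^1\nabla p(\nabla\Phi+t\nabla u)\,dt .
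\end{equation}
Each derivative of $V$ or of the right side gains a factor $1/\rho$.

\begin{Lem}\label{lem:bloch}
Let $\Phi,\tilde\Phi$ be $\eta$-phases of two columns $f,\tilde f$ of $K_D^{-1}$, with sources in $L\Omega$, in a flat board. Suppose that their disc lies in $L\Omega$, has large radius $\rho$ and contains neither source, and that $\eta$ is small. Then $|D^j(\tilde\Phi-\Phi)|\le C\rho^{-j}$ on the half disc for $j=1,2$.
\end{Lem}

\begin{proof}
Choose an isothermal coordinate for $V$. Subtracting a Cauchy transform in \eqref{eq:belt}, we write $u=U+O(\eta)$ with $U$ holomorphic.

Suppose that $U$ has large oscillation on three quarters of the disc. By Bloch's theorem, $U$ maps some subdomain univalently onto a disc of radius $30$. For some positive $t\ne1$, this disc contains a rectangle that encloses two points of $\log t+2\pi i\ZZ$, and whose boundary stays at distance at least $1$ from that set.

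Approximate the preimage of the rectangle by a union of lattice squares. Along its boundary, $e^u/t-1$ is bounded away from zero, has argument changing by $O(\eta)$ per step, and winds twice. Since $\tilde f-tf=\re(e^\Phi(e^u-t))$, the dislocations of $\tilde f-tf$ inside sum to $4$. This contradicts Lemma \ref{lem:euler} with $k\le2$.

So $u$ has bounded oscillation, and Schauder's estimates finish the proof.
\end{proof}

We can now treat a flat board. Fix a compact subset of $\Omega$, and take $\eps$ small and then $L$ large. For $w$ in the dilate of that subset, put $f_w=K_D^{-1}(\cdot,w)$.

By \eqref{eq:res}, Proposition \ref{prop:phase} applies to $f_w$ at some point at distance of order $L$ from $w$. By \eqref{eq:two}, its conclusion supplies its hypothesis at all nearby points, with $C\eps$ in place of $\eps$. A chain of boundedly many discs then gives the following, for any $\delta>0$ fixed before $\eps$.
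\begin{equation}\label{eq:chain}
\parbox{0.85\linewidth}{About each point of the dilated compact set at distance at least $\delta L$ from $w$, the column $f_w$ has a $C\eps$-phase on a disc of radius of order $L$.}
\end{equation}
A phase obtained in this way, from any source, will be called a \emph{local phase} of the board.

\begin{Prop}\label{prop:main}
Let $\Phi$ be a local phase of a flat board. On a concentric disc of radius $cL$,
\[
K_D^{-1}(b,w)=2\re\frac{e^{\Phi(b)-\Phi(w)}}{Z_{\nabla\Phi(w)}(b-w)}
+|e^{\Phi(b)-\Phi(w)}|\cdot O\Bigl(\frac1{|b-w|^2}+\frac1L\Bigr).
\]
\end{Prop}

\begin{proof}
Take $w$ as origin, write $f=f_w$, and subtract a constant so that $\Phi(0)=0$. This does not affect the conclusion of Lemma \ref{lem:bloch}.

\emph{Approaching the source.} We claim that $f$ has a $C\eps$-phase on $B(x,c_0|x|/4)$ whenever $r_0\le|x|\le cL$, where $r_0$ is a constant. For $|x|$ of order $L$ this follows as \eqref{eq:chain} did.

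Suppose it holds on the circle $|x|=r$. By Lemma \ref{lem:bloch} and \eqref{eq:two}, there is a number $a$ such that $|f(b)|+|f(b+e_1)|\asymp a|e^{\Phi(b)}|$ within distance $cr$ of that circle. By \eqref{eq:res}, $a\ge ce^{-C\eps r}/r$. By \eqref{eq:cauchy},
\[
|f|\le Cra\,e^{\beta\cdot x+C\eps r}\quad\text{on }B_{(1+c)r}.
\]
For $r\ge r_0$, a bounded chain of applications of Proposition \ref{prop:phase} carries the lower bound $ae^{\beta\cdot x-C\eps r}$ to the circle of radius $r/2$. One more application, on discs of radius $r/8$, gives the claim there. The constants do not accumulate, because the bound in Lemma \ref{lem:bloch} is the same at every stage.

\emph{The size of the pole.} Let $\zeta$ be an isothermal coordinate, with $\nabla p(\nabla\Phi)\cdot\nabla\zeta=0$, normalized so that $\zeta(x)=Z_{\nabla\Phi(0)}(x)+O(|x|^2/L)$. Below, $\bar\partial$ refers to $\zeta$.

On each of the discs above write the phase of $f$ as $\Phi+u$. Then $|D^ju|\le C|x|^{-j}$ for $j=1,2$ on the half disc. Also
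\[
\sum_d\epsilon_de^{\Phi(x+d)}\bigl(e^{u(x+d)-u(x)}-1\bigr)=0,
\]
and so $\bar\partial u=O(|x|^{-2})$. By \eqref{eq:two}, the functions $e^u$ of overlapping discs agree up to a factor $1+O(1/|x|)$. A partition of unity joins them into a non-vanishing function $g$ on $r_0\le|x|\le cL$ with
\[
f=\re\bigl[e^\Phi g\,(1+O(1/|x|))\bigr],\qquad |\nabla g|\le\frac{C|g|}{|x|},\qquad|\bar\partial g|\le\frac{C|g|}{|x|^2}.
\]

The source has dislocation $-2$, so $g$ has winding number $-1$ and $\log(\zeta g)$ is single-valued. Its $\bar\partial$-derivative has a bounded Cauchy transform. Subtracting this transform leaves a holomorphic function on an annulus. It has bounded oscillation on each circle, and the same mean on all of them. Hence $|g|\asymp a/|x|$ for a single number $a$.

From now on let $\theta\in\Sigma$ be within $O(1/L)$ of $\nabla\Phi(0)$, and put $\ell=\sqrt L$. Differentiating $p(\nabla\Phi)$ shows that $D^2\Phi(0)\,p'=O(L^{-2})$. Thus, for some $\gamma=O(1/L)$,
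\begin{equation}\label{eq:taylor}
\Phi(x)=\theta\cdot x+\gamma Z(x)^2+O(|x|/L)\qquad\text{for }|x|=O(\ell).
\end{equation}
For $4r_0\le\rho=O(\ell)$, formula \eqref{eq:cauchy} gives
\[
|f-G_\theta|\le C(a+1)e^{\beta\cdot x}/\rho\quad\text{on }B_{\rho/2}.
\]
Take $\rho$ to be a large constant and look at $|x|\approx r_0$. This shows that $a\le C$.

\emph{Matching.} Now take $\rho$ to be a large multiple of $\ell$. By Lemma \ref{lem:plus} and \eqref{eq:G}, on $B_{2\ell}$ we have
\[
f=2\re\bigl[e^{\theta\cdot x}(1/Z+q(Z))\bigr]+O(e^{\beta\cdot x}|x|^{-2}),
\]
with $q$ holomorphic and $O(1/\ell)$. Put $E_0=2e^{-\gamma Z^2}(1+Zq(Z))$. By \eqref{eq:taylor},
\begin{equation}\label{eq:inner}
f=\re(e^\Phi E_0/Z)+O(|e^\Phi|\,|x|^{-2})\quad\text{on }B_{2\ell}.
\end{equation}
By \eqref{eq:two}, $E_0=\zeta g+O(1/\ell)$ for $\ell\le|x|\le2\ell$. Join the two functions with a cutoff. We obtain a bounded function $E$, equal to $E_0$ on $B_\ell$ and to $\zeta g$ outside $B_{2\ell}$, with $|\bar\partial E|\le C(\ell+|x|)^{-2}$.

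The Cauchy transform of $\bar\partial E$ is $O(1/\ell)$. So $E$ is within $O(1/\ell)$ of a bounded holomorphic function on a disc of radius $cL$. Since $E(0)=2$,
\[
E=2+O(1/\ell+|x|/L).
\]
On $B_\ell$, the Schwarz lemma applied to $E_0-2$ improves this to $2+O(|x|/L)$. Outside $B_\ell$ the term $1/\ell$ is already $O(|x|/L)$. Substituting in \eqref{eq:inner}, and in the formula for $f$ in terms of $g$, proves the proposition.
\end{proof}

It remains to look closely at short distances. Take any point of the inner half of the disc as origin, with $\theta$, $\gamma$ and $\ell$ as in \eqref{eq:taylor}. Put $R=K_D^{-1}-G_\theta$. For $|b|,|w|=O(\ell)$ and $|b-w|\asymp\ell$, Proposition \ref{prop:main} says that
\begin{equation}\label{eq:R}
\begin{gathered}
R(b,w)=2\re\bigl[e^{\theta\cdot(b-w)}A_0(Z(b),Z(w))\bigr]+O(e^{\beta\cdot(b-w)}/L),\\
A_0(X,Y)=\frac{e^{\gamma(X^2-Y^2)}-1}{X-Y}.
\end{gathered}
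\end{equation}
Use the second formula in \eqref{eq:cauchy}, with two circles whose radii are different large multiples of $\ell$. Treat both factors $G_\theta$ as in Lemma \ref{lem:plus}. This gives, exactly,
\[
R(b,w)=2\re\bigl[e^{\theta\cdot(b-w)}A_1(b,w)+e^{\theta\cdot b-\bar\theta\cdot w}A_2(b,w)\bigr],
\]
where $A_1,A_2$ are holomorphic and $O(1/\ell)$ on $\BB_{C\ell}\times\BB_{C\ell}$.

By \eqref{eq:CR}, at real points $A_1$ is a holomorphic function of $(Z(b),Z(w))$ and $A_2$ is one of $(Z(b),\overline{Z(w)})$. This holds up to errors that are $O(\ell^{-2})$ and have gradient $O(\ell^{-3})$. Compare with \eqref{eq:R}, using \eqref{eq:two} in each variable. We find that $A_1-A_0$ and $A_2$ are $O(1/L)$ when $|Z(b)|=\ell$ and $|Z(w)|=\ell/2$. By Cauchy's estimates on this bidisc, at the origin they are $O(1/L)$ and their gradients are $O(L^{-3/2})$. For bounded $b,w$, then,
\[
A_1=a+\gamma Z(b+w)+O(L^{-3/2}),\qquad A_2=\kappa+O(L^{-3/2}),\qquad a,\kappa=O(1/L).
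\]
Moving $\theta$ by $a\tau+O(L^{-2})$ absorbs $a$. This is the expansion in part (b), with $L$ for $n$.

In particular, the pattern probabilities near any point $x$ are, up to $O(1/L)$, those of the Gibbs measure of slope
\begin{equation}\label{eq:slope}
s(x)=\tfrac1\pi\im\nabla\Phi(x)+(-\tfrac12,\tfrac12).
\end{equation}
So the mean of $(b-w)^\perp$ at $x$ and the discrete gradient of $H$ at $x$ both equal $s(x)+O(1/L)$.

\begin{Thm}
Parts \textup{(a)} and \textup{(b)} of the Main Result hold.
\end{Thm}

\begin{proof}
Apply the above with $L=\delta n$. The functions $(\Phi(nx)-\Phi(0))/n$ are bounded in $C^3$. By \eqref{eq:slope}, their imaginary parts converge in $C^2$ to $\pi h$ plus an affine function. Hence $h$ is $C^2$ near $0$, $s_n\to\nabla h(0)$, and
\[
n\im\bigl(\gamma Z(x)^2\bigr)\to\tfrac\pi2\,D^2h(0)[x,x].
\]
Only optimality is left. If $D^2h(0)\ne0$, then $n\gamma$ has a non-zero limit. Translating a domino of direction $d$ by a fixed $x\in\ZZ^2$ changes its probability by
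\[
4\epsilon_d\re\bigl(\gamma Z(x)e^{\theta\cdot d}\bigr)+O(|\kappa|)+o(1/n),
\]
where the constant in $O(|\kappa|)$ does not depend on $x$. For a suitable fixed $x$ this is at least $1/n$.
\end{proof}

\section{Large patterns}

A pattern filling $B_r$ has a determinant of order $r^2$ and exponentially small probability, so estimating its entries is not enough. We shall instead estimate the ratio of two such determinants.

Let $r\to\infty$ with $r=o(n)$. A Gibbs measure satisfies (a) and \eqref{eq:slope} with $\Phi=\theta\cdot x$, and that is all we need of the second sequence. For a vector field $a$ supported in the unit disc, put
\[
Y_a=\frac1r\sum_{bw\text{ in the tiling}}a(b/r)\cdot(b-w)^\perp .
\]

\begin{Lem}\label{lem:var}
$\Var Y_a\le C\|a\|_{C^1}^2$.
\end{Lem}

\begin{proof}
The covariance of distinct edges $bw$ and $b'w'$ is
\[
-K(w,b)K(w',b')K^{-1}(b,w')K^{-1}(b',w).
\]
Fix the first edge and the direction of the second, and put $x=b'-b$. By (a), the covariance is
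\[
\re\bigl[\alpha_1Z(x)^{-2}+\alpha_2e^{2i\im\Phi(b+x)}|Z(x)|^{-2}\bigr]+O\bigl(|x|^{-3}+(n|x|)^{-1}\bigr),
\]
with bounded $\alpha_1,\alpha_2$ and $Z=Z_{\nabla\Phi(b)}$. Each term sums against $a((b+x)/r)$ to $O(\|a\|_{C^1})$. For the first, use that $Z^{-2}$ has mean zero on the ellipses $|Z|=\text{const}$. For the second, sum by parts in $x_1$, since $2\im\partial_1\Phi$ stays away from $2\pi\ZZ$. There are $O(r^2)$ choices of the first edge.
\end{proof}

Suppose that two measures have local phases $\Phi,\tilde\Phi$, at scales at least $L\ge cr$, with gradients near the same $\theta$. Consider $u=\tilde\Phi-\Phi$ as a function of $y=x/r$, on a fixed disc $B$ inside the unit disc. By \eqref{eq:slope} and a Riemann sum, for $a$ supported in $B$,
\begin{equation}\label{eq:mean}
\tilde\EE Y_a-\EE Y_a=\frac1\pi\int a\cdot\im\nabla_yu+\|a\|_{C^1}\,O\bigl(r/L+\max_{rB}|\nabla\tilde\Phi-\nabla\Phi|\bigr).
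\end{equation}
By \eqref{eq:belt}, $V\cdot\nabla_yu=O(r/L)$, together with its derivatives. This expresses $\nabla\re u$ through $\nabla\im u$, and gives a second order elliptic equation for $\im u$. Interior estimates then yield, on any smaller disc $B'$,
\begin{equation}\label{eq:ell}
\osc_{B'}u\le C\bigl(\|\im\nabla_yu\|_{H^{-4}(B)}+r/L\bigr).
\end{equation}

\begin{Thm}
Part \textup{(c)} of the Main Result holds.
\end{Thm}

\begin{proof}
Let $\Phi,\Phi'$ be the two phases, and $u=\Phi'-\Phi$. Summing \eqref{eq:slope} along paths shows that, on $B_r$,
\begin{equation}\label{eq:H}
H'-H=\tfrac1\pi\im u+\text{const}+O(r/n).
\end{equation}
Under either hypothesis of (c) the limiting slopes agree, so $\nabla\Phi'-\nabla\Phi\to0$ uniformly on $B_r$.

Suppose first that the total variation distance on $B_r$ tends to zero. By Lemma \ref{lem:var} and the Cauchy--Schwarz inequality, $\EE'Y_a-\EE Y_a=o(\|a\|_{C^1})$ uniformly in $a$. Now \eqref{eq:mean}, \eqref{eq:ell} and \eqref{eq:H} give the converse assertion.

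Suppose next that $\osc_{B_r}(H'-H)\to0$. By \eqref{eq:H} and \eqref{eq:ell}, $u$ is constant up to $o(1)$ on each smaller disc. Fix $\lambda<\lambda_1<\lambda_2<1$. Call a pair $b,w$ \emph{separated} if one of them lies within distance $1$ of the circle of radius $\lambda_1r$, and the other within distance $1$ of the circle of radius $\lambda_2r$. Put $\Gamma=K_D^{-1}$, and let $\Gamma+R$ be the second coupling function. By (a),
\begin{equation}\label{eq:small}
R(b,w)=o(1/r)\,|e^{\Phi(b)-\Phi(w)}|\quad\text{for separated }b,w.
\end{equation}

Let $M$ be the random pattern of dominoes meeting $B_{\lambda r}$ in the first board. The board $D-M$ has mean height $\EE[\,\text{height}\mid M]$. This function is Lipschitz on $B_r$. By Lemma \ref{lem:var}, after rescaling by $r$ and up to constants, it converges uniformly in probability to the plane of slope $\nabla h(0)$. Proposition \ref{prop:rough} applies, at scale $r$, along any sequence of patterns for which this convergence holds. So for each $\eps$, with probability tending to one, $D-M$ is $(\eps,r)$-flat on an annulus containing both circles.

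Cover a slightly smaller annulus, still containing the circles, by finitely many small discs. On each of them $D-M$ has a local phase $\Phi^M$, and Proposition \ref{prop:main} holds. Lemma \ref{lem:var} bounds the second moment of the functional $a\mapsto\EE[Y_a\mid M]-\EE Y_a$. Expanding in Fourier modes, and using $\sum_{k\in\ZZ^2\setminus0}|k|^{2-8}<\infty$, we see that its local $H^{-4}$ norm is bounded in probability. By \eqref{eq:mean} and \eqref{eq:ell}, so is the oscillation of each $\Phi^M-\Phi$.

Take $w$ near either circle. Proposition \ref{prop:main} bounds the column $K_{D-M}^{-1}(\cdot,w)$ at distance $cr$ from $w$. From there, follow a chain of discs as in \eqref{eq:chain}. On each of them, by Lemma \ref{lem:bloch}, the phase of the column differs from a $\Phi^M$ by a function of bounded oscillation. Therefore, uniformly over separated pairs,
\begin{equation}\label{eq:tight}
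|K_{D-M}^{-1}(b,w)|\le\frac{\Xi}r\,|e^{\Phi(b)-\Phi(w)}|,
\end{equation}
where $\Xi$ is bounded in probability.

Let $\Gamma_M$ be the submatrix of $\Gamma$ on the vertices of $M$. By Schur's complement formula,
\[
X:=\Gamma(\cdot,M)\,\Gamma_M^{-1}\,\Gamma(M,\cdot)=\Gamma-K_{D-M}^{-1}
\]
outside $M$. So $X$ also satisfies a bound of the form \eqref{eq:tight}. Let $J,\tilde J$ belong to the two circles. By \eqref{eq:cauchy} and the identity $\det(I+AB)=\det(I+BA)$,
\[
\frac{\PP'(M)}{\PP(M)}=|\det(I+\Gamma_M^{-1}R_M)|=|\det(I-JR\tilde JX)| .
\]
The last determinant has order $O(r)$ and involves only separated pairs. Conjugate by $|e^\Phi|$. Then $JR\tilde J$ has Hilbert--Schmidt norm $o(1)$ by \eqref{eq:small}, and the relevant block of $X$ has Hilbert--Schmidt norm bounded in probability. Their product tends to zero in trace norm, so $\PP'(M)/\PP(M)\to1$ in probability. The total variation distance equals $\EE(1-\PP'(M)/\PP(M))_+$, and so it tends to zero.
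\end{proof}

\section{In perspective}

Part (c) tells us exactly how far a single Gibbs measure can be trusted. By \eqref{eq:slope}, $H_n$ differs on $B_r$ from a plane of slope $s_n$ by $O(r^2/n)$. So $\mu_{s_n}$ is correct in total variation for $r=o(\sqrt n)$. If $D^2h(0)\ne0$, no plane is within $o(1)$ of $H_n$ when $r$ is of order $\sqrt n$, and the approximation fails. The mean height itself continues to determine the law all the way up to $r=o(n)$. In particular, wherever the mean height of a board matches that of a liquid part of an Aztec diamond up to $o(1)$, Helfgott's determinants give the law of its tiling, up to $o(1)$ in total variation.

What have we given up by leaving the Aztec diamond? Our formulas are asymptotic rather than exact. We have not computed $\kappa$, or the part of $\Phi$ of order smaller than $n$, in terms of the boundary. Our hypothesis gives no rate for the convergence of $H_n$, which is why (b) is stated with $s_n$ and not with $\nabla h(0)$. Finally, our constants degenerate as the slope approaches the boundary of the liquid square, so the neighborhood of the arctic curve is not covered.

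\section{Acknowledgements}

The exponential form in (a) is the one familiar from saddle-point analysis of exact formulas, and from Kenyon's construction \cite{KenH} for honeycomb domains with specially chosen boundaries. The iteration in Proposition \ref{prop:phase} follows the scheme of improvement of flatness in elliptic regularity theory. A descent through scales for random tilings, carried out on height functions, is central to \cite{Agg}.

\end{document}
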